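# Fourier restriction and oscillatory integral estimates for arbitrary phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1\le p\le 2\le q\le\infty$. We prove that the $L^p\to L^q$ norm of an oscillatory integral operator with an arbitrary smooth phase, in any number of variables, is attained up to a factor $\lambda^\epsilon$ by functions $e^{iP}1_B$. Here $P$ is a polynomial and $B$ is a cube in polynomial coordinates, both of bounded degree. In particular, these functions determine the Stein–Tomas exponent of every submanifold of finite type. The proof rests on polynomial partitioning in phase space.

## 1. Introduction

Let $d_1,d_2\ge1$ and $d_3\ge0$, and write $t=(y,x,\theta)\in\mathbb R^{d_1}\times\mathbb R^{d_2}\times\mathbb R^{d_3}$. Let $\Phi(t)$ be a real smooth function that is polynomial in $\theta$, and let $a\in C_c^\infty$. For $\lambda\ge1$ define
$$T_\lambda f(x):=\iint e^{i\lambda\Phi(y,x,\theta)}a(y,x,\theta)f(y)\,d\theta\,dy .$$
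For $d_3=0$ this is the general oscillatory integral operator. The phase $x\cdot\gamma(y)$ gives Fourier extension from a manifold, and $\theta\cdot\rho(x,y)$ gives the dyadic frequency pieces of a Radon transform. We study $\|T_\lambda\|_{p\to q}$ with no assumption on curvature or rank.

We begin with the earlier work. Nondegenerate phases were treated by Hörmander [H], Tomas and Stein; see [St, Chapter IX]. For $d_1=d_2=1$ and $d_3=0$, the sharp $L^2$ decay was found by Phong and Stein [PS] for analytic phases, and by Rychkov [R] and Greenblatt [Gb] for smooth ones. In more variables the known results concern special classes; see [GPT] and the recent papers [X], [CLY], [LT] on $2+1$ variables.

Ikromov and Müller [IM] found the sharp $L^2$ restriction exponent for analytic surfaces in $\mathbb R^3$. In higher co-dimension there are sufficient conditions due to Christ [C1] and Mockenhaupt [M]. Guo, Oh, Zhang and Zorin-Kranich [GOZZ] determined the decoupling exponents of all quadratic manifolds and deduced restriction estimates. The $L^2$ restriction problem is not settled even for these manifolds; see [CLMP].

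There are also theorems that identify a sufficient class of test functions. Lieb [L] proved that Gaussian kernels can be tested on Gaussians. For positive operators, Tao and Wright [TW] showed that Carnot–Carathéodory balls suffice for averages over curves, up to endpoints. Gressman [Gr] found a testing condition on one scaling line, and Christ [C2] suggested a role for sets of bounded algebraic complexity. Our result is a theorem of this kind for oscillatory kernels.

A *box of degree $k$* in $\mathbb R^d$ is a set $\alpha([0,1]^d)$, where $\alpha$ is a bijection of $\mathbb R^d$ and $\alpha,\alpha^{-1}$ are polynomial of degree at most $k$. A *chirp of degree $k$* is a function $e^{iP}1_B$, where $B$ is such a box and $P$ is a real polynomial of degree at most $k$. Put
$$\mathcal K_k(T):=\sup_{f,g\text{ chirps of degree }k}\frac{|\int Tf\cdot g|}{\|f\|_p\|g\|_{q'}} .$$

**Theorem 1.1.** *Let $1\le p\le2\le q\le\infty$. For all $\epsilon,M>0$ there are $k$ and $C$ such that, for all $\lambda\ge1$,*
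$$\mathcal K_k(T_\lambda)\le\|T_\lambda\|_{p\to q}\le C\lambda^\epsilon\,\mathcal K_k(T_\lambda)+C\lambda^{-M}.$$

Thus the operator norm is governed by a finite-dimensional family of scalar oscillatory integrals. Scalar integrals must appear in any general answer: for $\Phi=\varphi(x-y)$ and $a=a_0(x)a_1(x-y)$, the norm dominates $|\int e^{i\lambda\varphi}a_1|$. The class of chirps is also natural. It is generated from the indicator of a cube by polynomial changes of variables and polynomial modulations, which are symmetries of the problem.

The theorem is a testing criterion. It does not give a closed formula for the supremum, and it does not address endpoints.

Let us describe the proof. Suppose that $f$ is split into $N$ pieces with disjoint supports in phase space, and that only $N^{1/2}$ of them lie over any one point. Heuristically, the Hausdorff–Young inequality then bounds a typical piece by $N^{-1/2}\|f\|_p$, for every $p\le2$. If $g$ is split in a matching way, summing over the $N$ pairs costs nothing.

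The fibers of phase space are isotropic, so they have at most half its dimension. Polynomial partitioning therefore gives exactly the crossing number $N^{1/2}$. When the pieces concentrate on a subvariety, we partition again in its symplectic reduction. This stops only on an isotropic set, and there a change of variables and a modulation lower the frequency.

Two difficulties arise in the iteration. Curved phase space cutoffs are unbounded on $L^p$, so we use an amalgam norm and convert it back only once. Also, after rescaling, the phase space support of the kernel has to be described by complex critical points.

Polynomial partitioning is due to Guth and Katz [GK]. Guth [Gu] applied it to restriction theory in physical space, and its constant-degree form comes from [ST]. Decompositions adapted to curved regions of phase space go back to Fefferman and Phong [F]. The amalgam norms are Feichtinger's [Fe], and the deformation in Lemma 5.2 is a form of steepest descent. Our use of widely separated scales near subvarieties follows [GOZZ, Lemma 5.5], a lemma of Guo and Zorin-Kranich.

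**Organization of the paper.** Section 2 states applications, which are proved in Section 6. Sections 3 and 4 contain the geometry. Theorem 1.1 is proved in Section 5.

**Notation.** Implicit constants may depend on $\epsilon$, $M$, the dimensions, bounds for $\Phi$ and $a$, and the complexities of the sets involved. They never depend on scales. All *exponents* of scales are independent of complexities. Scales such as $\sigma,\tau,\lambda^{-1}$ may be assumed small. A quantity is *negligible* if it is $O(\lambda^{-M})$ for every $M$.

## 2. Some applications

### 2.1. Fourier restriction estimates

Let $\gamma:\mathbb R^d\to\mathbb R^N$ be smooth, let $b\in C_c^\infty(\mathbb R^d)$, and set
$$Ef(x):=\int e^{ix\cdot\gamma(\xi)}b(\xi)f(\xi)\,d\xi .$$
Assume that $\gamma$ has finite type, meaning that its derivatives of positive order span $\mathbb R^N$ at each point of $\operatorname{supp}b$. This includes $\gamma(\xi)=(\xi,\mathbf Q(\xi))$ for every linearly independent tuple $\mathbf Q$ of quadratic forms.

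**Corollary 2.1.** *Let $2\le q<\infty$. Suppose that for every $k$ we have $\|Ef\|_q\lesssim_k\|f\|_2$ for all chirps $f$ of degree $k$. Then $E:L^2\to L^{\tilde q}$ is bounded for every $\tilde q>q$.*

Hence chirps determine the Stein–Tomas exponent in every dimension and co-dimension. We do not show that the classical Knapp examples suffice, so [CLMP, Conjecture 1.16] is not resolved here.

### 2.2. Sublevel set estimates

For decay rates up to $1$, the criterion involves only volumes. Let $d_3=0$ and $a\ge0$. Define
$$\mathcal S_k(\lambda):=\sup\frac1{|B_1|^{1/p}|B_2|^{1/q'}}\int_{B_1\times B_2}a\cdot1_{\{|\Phi(y,x)-P_1(y)-P_2(x)|\le1/\lambda\}},$$
where the boxes $B_j$ and the real polynomials $P_j$ have degree $k$.

**Corollary 2.2.** *Let $1\le p\le2\le q\le\infty$ and $0<\nu\le1$. Then $\|T_\lambda\|_{p\to q}\lesssim_\epsilon\lambda^{-\nu+\epsilon}$ for all $\epsilon>0$ if and only if $\mathcal S_k(\lambda)\lesssim_{k,\epsilon}\lambda^{-\nu+\epsilon}$ for all $k$ and all $\epsilon>0$.*

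## 3. Isotropic sets

### 3.1. Tame sets

A set is *tame* if it is semialgebraic of complexity $O(1)$ and lies in a ball of radius $O(1)$ about the origin. A map is tame if its graph is tame. We use the following standard facts [BPR], [YC].

- First-order definitions of bounded length preserve bounded complexity, and tame surjections have tame sections.
- Tame maps are smooth outside a tame set of lower dimension.
- A tame set $X$ of dimension $n$ has $O(1)$ components and $n$-volume $O(1)$, and $\dim(\overline X\setminus X)<n$.

Let $F,G$ be semialgebraic functions of complexity $O(1)$ on a tame set $U\subset\mathbb R^n$. Finite fibers have $O(1)$ points, so the area formula gives
$$\int_U|\nabla F|\lesssim\sup|F|,\qquad\text{and for }n=2,\quad\int_U|dF\wedge dG|\lesssim\sup|F|\sup|G|.\tag{3.1}$$
Fix $s$ and let $K\ge1$. Apply the first inequality repeatedly, each time on the set where the previous derivatives are under control. We find that, outside a tame set of measure $O(1/K)$, the function $F$ is smooth and
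$$|\partial^\beta F|\le K^{|\beta|}\sup|F|\qquad(|\beta|\le s).\tag{3.2}$$

A *graph* is a smooth tame map on an open set $U\subset\mathbb R^n$ which, after a permutation of coordinates, has the form $\phi(t)=(t,G(t))$ with $|\nabla G|\lesssim1$. By cell decomposition, a tame set of dimension $n$ is the union of $O(1)$ graphs and a tame set of lower dimension.

**Lemma 3.1.** *Let $\phi$ be a graph over $U\subset\mathbb R^n$, $n\ge1$, and let $O(1)$ tame sets $\mathcal B_i\subset U$ be given. There is a tame set $X^-\subset\overline{\phi(U)}$ of dimension less than $n$ with the following property. If $\operatorname{dist}(\phi(t),X^-)\ge r$, then a ball of radius $\gtrsim r$ about $t$ lies in $U$ and is contained in, or disjoint from, each $\mathcal B_i$. In particular, $\phi(\mathcal B_i)$ lies within $O(|\mathcal B_i|^{1/n})$ of $X^-$.*

*Proof.* Let $U^\circ=U\setminus\bigcup\partial\mathcal B_i$ and $X^-=\overline{\phi(U^\circ)}\setminus\phi(U^\circ)$. Follow a segment from $t$ to a nearest point outside $U^\circ$. Its image has comparable length and ends in $X^-$. ∎

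### 3.2. Approximate isotropy

Give $\mathbb R^d\times\mathbb R^d$ the form $\omega=\sum d\xi_i\wedge dy_i$. Write $V_j=\mathbb R^{d_j}\times\mathbb R^{d_j}$, and give $V_1\times V_2$ the sum of the two forms.

**Definition 3.2.** A tame set $L$ is *$\sigma$-isotropic* if $\int_U|\gamma^*\omega|\lesssim\sigma$ for every tame map $\gamma:U\to L$ with $U\subset\mathbb R^2$. The constant may depend on the complexity of $\gamma$.

Bounded parts of the vertical fibers $\{y\}\times\mathbb R^d$ are $\sigma$-isotropic for every $\sigma$.

**Lemma 3.3.** *The $O(\sigma)$-neighborhood of a $\sigma$-isotropic set is $\sigma$-isotropic. If $\mathcal L\subset V_1\times V_2$ and $A\subset V_1$ are $\sigma$-isotropic, then so is*
$$\mathcal L(A):=\{w:(z,w)\in\mathcal L\text{ for some }z\in A\}.$$
*The same holds for $\mathcal L^{-1}$.*

*Proof.* For the first claim, choose a tame map into the set within $O(\sigma)$ of the given map, and use (3.1). For the second, lift the given map to $\mathcal L\cap(A\times V_2)$ and subtract. ∎

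### 3.3. Slabs

Let $\tau\le\varrho\le1$. After permuting coordinates, split $u=(u',u'')$ and consider a map
$$\alpha(u)=y_0+(\varrho u',\ \varrho G(u')+\tau u''),$$
together with a real polynomial $P(u)$. Here $|y_0|\lesssim1$, and $G,P$ are polynomials with degrees and coefficients $O(1)$. The associated *$\tau$-slab* is
$$\{(\alpha(u),\xi):\ |u|\lesssim1,\ |\xi|\lesssim1,\ |D\alpha(u)^T\xi-\nabla P(u)|\lesssim\tau\}.$$
The map $\alpha$ has a polynomial inverse and constant Jacobian at least $\tau^d$. Within distance $O(\tau)$ of the base of the slab,
$$|\partial^\beta\alpha^{-1}|\lesssim\tau^{-|\beta|}.\tag{3.3}$$

**Lemma 3.4.** *For $0<\epsilon<1$ there is a finite set $\mathcal E'\subset(0,1]$, depending only on $\epsilon,d_1,d_2$, with the following property. Let $A_1\subset V_1$ and $A_2\subset V_2$ be $\tau_0$-isotropic. Each $A_j$ can be partitioned into $O(1)$ parts so that, for any part of $A_1$ and any part of $A_2$, there is $\tau=\tau_0^r$ with $r\in\mathcal E'$ for which both parts are covered by $O(\tau^{-\epsilon})$ $\tau$-slabs.*

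*Proof.* Let $d=\max(d_1,d_2)$ and $b=\epsilon/(2d)$. We first prove the following claim.

*Let $A\subset V_j$ be $\tau$-isotropic and let $X\subset\mathbb R^{d_j}$ be tame of dimension at most $n$. There is a tame set $X^-$ of dimension less than $n$ such that $O(\tau^{-\epsilon})$ $\tau$-slabs cover all $(y,\xi)\in A$ with*
$$\operatorname{dist}(y,X)\le\tau,\qquad\operatorname{dist}(y,X^-)>\tau^{b/(2d)}.\tag{3.4}$$

For $n=0$ take $\alpha(u)=y_0+\tau u$ and $P=0$. Otherwise we may assume that $X$ is a graph $\phi(t)=(t,G(t))$. Put $K=\tau^{-b}$ and
$$F(t)=\{D\phi(t)^T\xi:\ (y,\xi)\in A,\ |y-\phi(t)|\le2\tau\}.$$
The identity $\xi\cdot d\phi=(D\phi^T\xi)\cdot dt$ and Lemma 3.3 show that $\{(t,\zeta):\zeta\in F(t)\}$ is $\tau$-isotropic. If all coordinates of $t$ except $t_i$ are fixed, its projection to the $(t_i,\zeta_i)$-plane therefore has area $O(\tau)$.

It follows that, outside a tame set of measure $O(1/K)$, no coordinate projection of $F(t)$ contains an interval of length $K\tau$. For such $t$, if $F(t)$ is nonempty, it lies within $O(K\tau)$ of $O(1)$ tame sections $\zeta_l(t)\in F(t)$. Isotropy gives $\int|d(\zeta_l\cdot dt)|\lesssim\tau$. After enlarging the exceptional set, we have $|d(\zeta_l\cdot dt)|\le K\tau$, and (3.2) holds for $G$ and $\zeta_l$ with $s\ge2+1/b$.

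Apply Lemma 3.1 to the exceptional set and to $\{t:F(t)\ne\emptyset\}$. This defines $X^-$. If $(y,\xi)$ satisfies (3.4) and $|y-\phi(t)|\le2\tau$, then all the preceding bounds hold on a ball of radius $\gtrsim K^{-1/(2d)}$ about $t$. Indeed, this ball is too large to lie in the exceptional set.

Cover these points $t$ by $O(\tau^{-\epsilon})$ balls of radius $\varrho=K^{-2}$, each centered at such a point $t_0$. On a fixed dilate of one of these balls, the function
$$P_l(t)=\int_0^1\zeta_l(t_0+r(t-t_0))\cdot(t-t_0)\,dr$$
satisfies $|\nabla P_l-\zeta_l|\lesssim\tau$. Replacing $G,P_l$ by their Taylor polynomials $\tilde G,\tilde P_l$ of degree $s-1$ causes an error $O(\tau)$ in $C^1$. Set
$$\alpha(u)=(t_0+\varrho u',\ \tilde G(t_0+\varrho u')+\tau u''),\qquad P(u)=\tilde P_l(t_0+\varrho u').$$
Then $y=\alpha(u)$ with $|u|\lesssim1$. For the appropriate $l$, the $u'$-component of $D\alpha^T\xi-\nabla P$ is $O(\varrho K^2\tau)=O(\tau)$. The $u''$-component is also $O(\tau)$. This proves the claim.

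Now put $\tau_{i+1}=\tau_i^{b/(2d)}$ for $0\le i\le2d$. Let $X_{d_j}$ be a ball containing the base of $A_j$. Define $X_{n-1}$ to be the union of the sets $X^-$ obtained from $A_j$ and $X_n$ at the scales $\tau_0,\dots,\tau_{2d}$.

Call $i$ *bad* for $(y,\xi)\in A_j$ if some $\operatorname{dist}(y,X_n)$ lies in $(\tau_i,\tau_{i+1}]$. At most $d$ indices are bad. If $i$ is not bad, then (3.4) holds at scale $\tau_i$ for the least $n$ with $\operatorname{dist}(y,X_n)\le\tau_i$. Partition $A_j$ according to the set of bad indices. For any two parts, some index is bad for neither. ∎

## 4. Partitioning phase space

**Proposition 4.1.** *For $0\le n\le2d_1$ and $\epsilon>0$ there is a finite set $\mathcal E\subset(0,1]$, depending only on $n,\epsilon,d_1$, with the following property.*

*Let $\mathcal L\subset V_1\times V_2$ be $\sigma$-isotropic, and let $\mathcal I$ be a family of $\sigma$-isotropic subsets of $V_1$ with uniform constants. Let $Z\subset V_1$ be a finite set within distance $O(\sigma)$ of a tame set of dimension at most $n$. Then there are $\tau=\sigma^r$ with $r\in\mathcal E$, and disjoint sets $Y\subset Z$, such that:*

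1. *$\sum_Y|Y|\gtrsim\tau^\epsilon|Z|$;*
2. *each $Y$ lies in a $\tau$-isotropic set;*
3. *$\sum_{Y\cap L\ne\emptyset}|Y|^{1/2}\lesssim\tau^{-\epsilon}|Z|^{1/2}$ for every $L\in\mathcal I$;*
4. *for every $w\in V_2$, the set $\mathcal L^{-1}(w)$ meets $O(\tau^{-\epsilon})$ of the sets $Y$.*

The proof is by induction on $n$ and occupies this section. For $n=0$ take the single set $Y=Z$. For $n\ge1$, let $r_0$ be the least exponent provided for $(n-1,\epsilon/2)$. Fix $b>0$ sufficiently small in terms of $\epsilon,r_0,d_1$. We may always pass to a fixed proportion of $Z$.

### 4.1. Reduction to constant rank

We may assume that each $z\in Z$ is within $O(\sigma)$ of a point $\phi(t_z)$, where $\phi$ is a single graph over $U\subset\mathbb R^n$. Let $\Omega=\phi^*\omega$, and put $\eta_e=\sigma^{b^{d_1-e}}$ for $0\le e\le d_1$.

Let $U_e$ be the set of $t$ for which $e$ is the least index with $|\Omega^{e+1}(t)|\le\eta_e$. These sets partition $U$, so we may assume that all $t_z$ lie in one $U_e$. If $e=0$, then $\phi(U_0)$ is $\eta_0$-isotropic by (3.1), and we take $Y=Z$.

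Suppose $e\ge1$, and write $\eta=\eta_e$ and $\kappa=\eta^b$. Fix $s\ge2+1/b$. By (3.2), outside a tame subset of $U_e$ of measure $O(\kappa)$,
$$|\Omega^e|>\kappa,\qquad|\Omega^{e+1}|\le\eta,\qquad|\nabla\Omega^{e+1}|\lesssim\eta/\kappa,\qquad|\partial^\beta\Omega|\lesssim\kappa^{-2|\beta|}\quad(|\beta|\le s).\tag{4.1}$$
Apply Lemma 3.1 to $U_e$ and this exceptional set. If half of the points $\phi(t_z)$ are within $\kappa^{1/(2n)}$ of $X^-$, we finish by the induction hypothesis with $\kappa^{1/(2n)}$ in place of $\sigma$.

Otherwise there is a closed ball $B$ of radius $\kappa^8$ that contains a proportion $\gtrsim\kappa^{8n}$ of the $t_z$, and (4.1) holds on the concentric ball of radius $\kappa$. Discard the other points and move the center of $B$ to the origin.

### 4.2. Symplectic reduction

Order the coordinates as $t=(u,v)$, with $u\in\mathbb R^{2e}$, so that the $u$-block of $\Omega(0)$ has Pfaffian $\gtrsim\kappa$ in absolute value. This persists for $|t|\ll\kappa^3$. Let $\omega_0$ be the restriction of $\Omega$ to $v=0$. As a matrix,
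$$\|\omega_0\|\lesssim1,\qquad\|\omega_0^{-1}\|\lesssim\kappa^{-1}.\tag{4.2}$$

**Lemma 4.2.** *There is a polynomial map $h:B\to\mathbb R^{2e}$ of degree less than $s$ such that*
$$|\Omega-h^*\omega_0|\le\eta^{1/2},\qquad\|\partial_uh-I\|\le1/2.$$

*Proof.* Define vector fields $\mathcal V_i=\partial_{v_i}+\sum_lA_{il}\partial_{u_l}$ by requiring $\Omega(\mathcal V_i,\partial_{u_l})=0$ for all $l$. Then $|\partial^\beta A|\lesssim\kappa^{-1-3|\beta|}$, and
$$\iota_{\mathcal V_i}\Omega=\sum_j\Omega(\mathcal V_i,\mathcal V_j)\,dv_j .$$
Up to a constant, $\Omega(\mathcal V_i,\mathcal V_j)$ is a coefficient of $\Omega^{e+1}$ divided by the Pfaffian of the $u$-block. Hence $\iota_{\mathcal V_i}\Omega=O(\eta\kappa^{-C})$ in $C^1$, where $C$ is absolute.

For $t=(u,v)\in B$ and $0\le r\le1$, solve
$$\partial_rH_r(t)=-\sum_iv_i\,\mathcal V_i(H_r(t)),\qquad H_0(t)=t .$$
Then $H_1(t)=(h_0(t),0)$ and $h_0(u,0)=u$. In the variables $u/\kappa^5$ and $v/\kappa^6$, this equation has coefficients bounded in $C^s$. Thus the solution exists and $|\partial^\beta H_r|\lesssim\kappa^{5-6|\beta|}$. Since $\Omega$ is closed, the homotopy formula gives
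$$h_0^*\omega_0-\Omega=-d\int_0^1\sum_iv_i\,H_r^*(\iota_{\mathcal V_i}\Omega)\,dr=O(\eta\kappa^{-C}).$$
Let $h$ be the Taylor polynomial of $h_0$ of degree $s-1$. On $B$ the $C^1$ error is $O(\kappa^{2s-3})=O(\eta)$, and $\partial_uh_0=I+O(\kappa)$. The lemma follows because $b$ is small. ∎

### 4.3. Images of isotropic sets and of fibers

Put $\zeta=\eta^{1/(10d_1)}$. For $L\subset V_1$ write
$$\tilde L=\{t\in B:\operatorname{dist}(\phi(t),L)\le C\sigma\},$$
with $C$ so large that $z\in L$ implies $t_z\in\tilde L$.

**Lemma 4.3.** *For $L\in\mathcal I$, the set $h(\tilde L)$ lies within distance $\zeta/2$ of a tame set $L'$ of dimension at most $e$.*

*Proof.* A tame map $\gamma$ from a planar set to $h(\tilde L)$ lifts to $\tilde L$. By Lemma 4.2 and (3.1), $\int|\gamma^*\omega_0|\lesssim\eta^{1/2}$.

A subspace of $\mathbb R^{2e}$ of dimension $m>e$ contains a nonzero vector together with its image under the matrix $\omega_0$. By (4.2), the restriction of $\omega_0$ to this subspace has norm $\gtrsim\kappa$. Slicing by coordinate planes, we see that every $m$-dimensional graph in $h(\tilde L)$ has a base of measure $O(\eta^{1/2}/\kappa)=O(\eta^{1/4})$.

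By Lemma 3.1, such a graph lies within $O(\eta^{1/(8e)})$ of a lower-dimensional tame subset of the compact set $h(\tilde L)$. Apply this for $m=2e,\dots,e+1$. ∎

For $w\in V_2$ let $N_w=\widetilde{\mathcal L^{-1}(w)}$. Call $w$ *wide* if some coordinate projection of $h(N_w)$ contains an interval of length $\zeta$. If $w$ is not wide, then $h(N_w)$ is covered by $O(1)$ cubes of side $\zeta$. Let $\mathcal B$ be the union of the sets $N_w$ over all wide $w$. This is a tame set.

**Lemma 4.4.** $|\mathcal B|\le\zeta$.

*Proof.* Suppose not. Then there are an index $i$, a tame set $\mathcal B'\subset\mathcal B$ of measure $\gtrsim\zeta$, and tame maps $w(t),c(t),\gamma(t,r)$ such that
$$t\in N_{w(t)},\qquad\gamma(t,r)\in N_{w(t)},\qquad h_i(\gamma(t,r))=c(t)+\zeta r$$
for $t\in\mathcal B'$ and $0<r<1$. Put $\Gamma=h\circ\gamma$.

Both $(\phi\circ\gamma,w)$ and $(\phi,w)$ take values within $O(\sigma)$ of $\mathcal L$. Apply isotropy to both maps on all coordinate planes, integrate, and subtract. The contribution of $w$ cancels, and Lemma 4.2 yields
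$$\int_{\mathcal B'\times(0,1)}|\Gamma^*\omega_0-h^*\omega_0|\lesssim\eta^{1/2}.$$
Here $h^*\omega_0$ has no $dr$-component. Also $\int|D\Gamma|\lesssim1$ by (3.1). So at some point
$$|D\Gamma|\lesssim\zeta^{-1},\qquad|\Gamma^*\omega_0-h^*\omega_0|\lesssim\eta^{1/2}\zeta^{-1}.$$

At this point let $S=\partial_u\Gamma$. By (4.2) and Lemma 4.2, the least singular value of $S^T\omega_0S$ is $\gtrsim\kappa$. Hence the least singular value of $S^T\omega_0$ is $\gtrsim\kappa\zeta$. The $du\wedge dr$-components give $|S^T\omega_0\,\partial_r\Gamma|\lesssim\eta^{1/2}\zeta^{-1}$. Since $|\partial_r\Gamma|\ge\zeta$, we obtain $\kappa\zeta^3\lesssim\eta^{1/2}$, which is false. ∎

### 4.4. Proof of Proposition 4.1

We use three facts about polynomials of degree at most $D$ on $\mathbb R^{2e}$.

- For every finite multiset there is a nonzero such polynomial for which each *cell*, or component of the complement of the zero set, contains a proportion at most $C_1D^{-2e}$ of the multiset [GK].
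- A tame set of dimension at most $e$ meets at most $C_2D^e$ cells [BB].
- In a bounded region, the $\zeta$-neighborhood of the zero set has measure $O_D(\zeta)$ [W].

The constants $C_1,C_2\ge1$ do not depend on $D$.

Set aside the points with $t_z\in\mathcal B$ as one *piece*. The remaining points form the root of a tree. At each node, choose a partitioning polynomial for the corresponding points $h(t_z)$. Those within $\zeta$ of the zero set form a piece. The others, grouped by cells, form the children.

Different nodes of the same depth have $\zeta$-separated images, so there are $O(\zeta^{-2e})$ of them. A node of depth $l$ has at most $(C_1D^{-2e})^l|Z|$ points. For large $D$, at most half of $Z$ therefore survives to depth
$$l_0=1+O\big(\log(1/\zeta)/\log D\big).$$
We stop there and discard the survivors.

If a child contains a point of $L\in\mathcal I$, then its cell meets the set $L'$ of Lemma 4.3. Thus $L$ meets at most $(C_2D^e)^l$ nodes of depth $l$. Summing over the pieces $Z'$, we get
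$$\sum_{Z'\cap L\ne\emptyset}|Z'|^{1/2}\lesssim|Z|^{1/2}\sum_{l\le l_0}(C_2C_1^{1/2})^l\lesssim\kappa^{-1}|Z|^{1/2},\tag{4.3}$$
provided that the constant $D$ is large enough.

If $w$ is wide, then $\mathcal L^{-1}(w)$ meets only the first piece. Otherwise it meets $O(1)$ nodes of each depth, by separation. In either case it meets $O(l_0)=O(\kappa^{-1})$ pieces.

For each piece, the parameters $t_z$ lie in a tame set of measure $O(\zeta)$. For the first piece this is Lemma 4.4. For the others it holds because $u\mapsto h(u,v)$ is bi-Lipschitz. By Lemma 3.1, each piece lies within $O(\zeta^{1/n})$ of a tame set of dimension less than $n$.

Apply the induction hypothesis to each piece, with $\zeta^{1/n}$ and $\epsilon/2$ in place of $\sigma$ and $\epsilon$. Pigeonhole so that the resulting $\tau$ is the same for all retained pieces. Since $\tau\le\zeta^{r_0/n}$, our choice of $b$ ensures that $\kappa^{8n}\ge\tau^{\epsilon/2}$. The localization in Section 4.1, the bound (4.3) and the count for $\mathcal L^{-1}(w)$ thus each lose $O(\tau^{-\epsilon/2})$. This gives properties 1–4. ∎

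## 5. Induction on scales

Fix $0<\epsilon<1/6$ and put $\sigma=\lambda^{-\epsilon}$, $p_1=p$ and $p_2=q'$. It suffices to prove the upper bound in Theorem 1.1 with a loss $\lambda^{C\epsilon}$, where $C$ depends only on the dimensions. The lower bound is trivial.

Use smooth partitions of unity at scale $\sigma$ in $x$ and in $y$ to split $T_\lambda$ into $O(\sigma^{-d_1-d_2})$ operators. Each has testing constant $O(\mathcal K_k(T_\lambda))$, by Fourier inversion of the cutoffs. In each one, replace $\Phi$ by a Taylor polynomial in $(y,x)$ of high degree. The kernel, the norm and the testing constant change by $O(\lambda^{-M})$.

We may therefore assume that $\Phi$ is a polynomial of degree $O(1)$, and that $|\partial^\beta a|\lesssim\sigma^{-|\beta|}$. Write $\Lambda(f_1,f_2)=\int T_\lambda f_1\cdot f_2$.

### 5.1. Wave packets and rescaling

Fix $\chi,\psi\in C_c^\infty(\mathbb R^d)$ with $\sum_{m\in\mathbb Z^d}\chi(\cdot-m)=1$ and $\psi=1$ on $\operatorname{supp}\chi$. For $\sigma^{-5}\le R\le\lambda$ let
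$$\ell=\frac1{\sigma^2R},\qquad\chi_m=\chi(\cdot/\ell-m),\qquad\psi_m=\psi(\cdot/\ell-m).$$
An *$R$-array* is a family $c=(c_m(\xi))_m$ that vanishes unless the phase space point $(\ell m,\xi/R)$ is $O(1)$. For $1\le p\le2$ put
$$f_c=\sum_m\chi_m\check c_m,\qquad\|c\|_p=\Big(\sum_m\|c_m\|_{L^{p'}}^p\Big)^{1/p}.$$
We write $c|_A$ for the restriction of $c$ to the points $(\ell m,\xi/R)\in A$. Restriction does not increase the norm.

For a polynomial automorphism $\alpha$ and a real polynomial $P$, let
$$W_{\alpha,P}f=|\det D\alpha|^{-1/p}\,(e^{iP}f)\circ\alpha^{-1}.$$
These maps are isometries of $L^p$, and they are closed under composition.

**Lemma 5.1.** *Let $R\ge\sigma^{-6}$ and $\sigma\le\tau\le1$. Let $c$ be an $R$-array supported in the $\tau$-slab given by $(\alpha,P)$. There is a $\tau R$-array $\tilde c$ such that*
$$\|\tilde c\|_p\lesssim\|c\|_p,\qquad\|f_c-W_{\alpha,RP}f_{\tilde c}\|_\infty\lesssim_M\lambda^{-M}\|c\|_p\quad\text{for every }M.$$

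*Proof.* Let $J=|\det D\alpha|$, and let $\psi_n'$ denote the cutoffs at the scale $\ell'=\ell/\tau$. Define
$$(Sc)_n(\eta)=1_{|\eta|\le C\tau R}\,\big(\psi_n'\,e^{-iRP}f_c\circ\alpha\big)^\wedge(\eta),\qquad\tilde c=J^{1/p}Sc .$$
Without the frequency cutoff we would have $f_c=W_{\alpha,RP}f_{\tilde c}$ exactly.

To bound the discarded part, fix $m$ and $\xi$ and consider the phase $\xi\cdot\alpha(u)-RP(u)-\eta\cdot u$. By (3.3), the support of $\chi_m\circ\alpha$ has diameter $O(\ell')=O(\tau)$. So the slab condition makes the gradient of the phase at least $|\eta|/2$ on this support, when $|\eta|>C\tau R$. The higher derivatives of the phase are $O(R)$, and the amplitude is smooth at scale $\ell$. Each integration by parts therefore gains $(\ell|\eta|)^{-1}\le\sigma\tau R/|\eta|$. This proves the error bound.

Each $m$ interacts with $O(1)$ indices $n$. By Plancherel's theorem, $\|Sc\|_2\lesssim J^{-1/2}\|c\|_2$.

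For $p=1$, write the contribution of $c_m$ to $(Sc)_n(\eta)$ as $J^{-1}\int g\,\check c_m$, where
$$g=\chi_m\cdot\big(\psi_n'\,e^{-i(RP+\eta\cdot u)}\big)\circ\alpha^{-1}.$$
By (3.3), the derivatives of order $j\ge2$ of the phase of $g$ are $O(R\tau^{-j})$. This is $O(\ell^{-j})$ because $R\ge\sigma^{-6}$. Thus $g$ is a linearly modulated bump at scale $\ell$, and $\|\hat g\|_1\lesssim1$. It follows that $\|Sc\|_1\lesssim J^{-1}\|c\|_1$.

Interpolation of mixed norms [BP] gives $\|Sc\|_p\lesssim J^{-1/p}\|c\|_p$. ∎

### 5.2. The phase space support of the kernel

In the next lemma there is no bound on the coefficients of the polynomials.

**Lemma 5.2.** *Let $\iota(t)=(t,\pi(t))$ and $\Psi(t)$ be real polynomial maps of degree $O(1)$ on $\mathbb R^N$, with $\Psi$ scalar. Give $\mathcal M=\iota(\mathbb C^N)$ the induced Hermitian metric. Let $A$ be a smooth function supported in a real rectangular box $Q$ inside a ball of radius $O(1)$. Assume $|\partial^\beta A|\lesssim\ell^{-|\beta|}$, where $\ell\le1$.*

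*If $K\ge1$ and $\|d\Psi\|\ge K/\ell$ at all points of $\mathcal M$ within $3\ell$ of $Q$, then for every $M$*
$$\Big|\int_{\mathbb R^N}e^{i\Psi}\,A\circ\iota\;dt\Big|\lesssim_M\ell^{-1}K^{-M}.$$

*Proof.* Put $\delta=\ell K^{-1/2}$ and define the compact tame sets
$$\mathcal M_1=\{w\in\mathcal M:\ \operatorname{dist}(w,Q)\le3\ell,\ |\operatorname{Im}w|\le\delta,\ \operatorname{Im}\Psi\ge0\},$$
$$\mathcal M_0=\{w\in\mathcal M_1:\ \operatorname{Im}\Psi\ge K^{1/2}\ \text{ or }\ \operatorname{dist}(\operatorname{Re}w,Q)\ge\ell\}.$$
Let $\Sigma$ be the set of real points of $\mathcal M$ within $2\ell$ of $Q$, oriented by $t$.

Move $\Sigma$ for time $\delta$ along the unit gradient field of $\operatorname{Im}\Psi$ on $\mathcal M$. The function $\operatorname{Im}\Psi$ increases at rate $\|d\Psi\|\ge K/\ell$. So the homotopy stays in $\mathcal M_1$, keeps $\partial\Sigma$ in $\mathcal M_0$, and ends in $\mathcal M_0$. Hence $[\Sigma]=0$ in $H_N(\mathcal M_1,\mathcal M_0)$.

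Triangulate $\mathcal M_1$ with bounded complexity, compatibly with $\mathcal M_0$ and $\Sigma$ [BPR]. Then $\Sigma=\partial\mathfrak c+\mathfrak c_0$ for simplicial chains $\mathfrak c$ in $\mathcal M_1$ and $\mathfrak c_0$ in $\mathcal M_0$. Only $O(1)$ combinatorial types occur, so the coefficients may be chosen $O(1)$. The simplices are tame, so both chains have mass $O(1)$.

Extend $A$ by
$$\tilde A(x+iy)=\sum_{|\beta|\le2M}\partial^\beta A(x)\frac{(iy)^\beta}{\beta!},$$
taking $M$ to be an integer. On $\mathcal M_1$ we have $|\tilde A|\lesssim1$, $|\bar\partial\tilde A|\lesssim\ell^{-1}K^{-M}$ and $|e^{i\Psi}|\le1$. On $\mathcal M_0$ we have $|e^{i\Psi}\tilde A|\lesssim e^{-\sqrt K}$. Now apply Stokes' theorem for semialgebraic chains [P] to the form $e^{i\Psi}\tilde A\,dt_1\wedge\dots\wedge dt_N$. ∎

A *frame at scale $R$* is a pair of isometries $W_j=W_{\alpha_j,P_j}$ of $L^{p_j}(\mathbb R^{d_j})$ such that $\alpha_j,\alpha_j^{-1},P_j$ have degree $O(1)$ and $|\det D\alpha_j|\ge(R/\lambda)^{d_j}$. For $R$-arrays $c_1,c_2$ put
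$$\Lambda_W(c_1,c_2)=\Lambda(W_1f_{c_1},W_2f_{c_2}).$$

**Lemma 5.3.** *For every frame there is a $\sigma$-isotropic set $\mathcal L\subset V_1\times V_2$ with the following property. Let $c_j$ be $R$-arrays with $\|c_j\|_{p_j}\le1$, supported in cubes of side $\sigma$ with centers $z_j$. If $(z_1,z_2)\notin\mathcal L$, then $\Lambda_W(c_1,c_2)$ is negligible.*

*Proof.* Set
$$\pi_1(t)=\alpha_1^{-1}(y),\quad\pi_2(t)=\alpha_2^{-1}(x),\quad\iota=(t,\pi_1,\pi_2),\quad\Psi_0=\lambda\Phi+\sum_jP_j\circ\pi_j .$$
Let $\mathcal L$ consist of the real points $(y_j,\xi_j)_{j=1,2}$ of size at most $C$ for which there are complex vectors $t,v$ satisfying
$$|t|\le C,\quad|\pi_j(t)-y_j|\le C\sigma,\quad|v|\le C\sigma,\quad R^{-1}d\Psi_0+\sum_j\xi_j\cdot d\pi_j=v\cdot d\iota\ \text{ at }t .$$
This set is tame. Along a tame map from a planar set to $\mathcal L$, choose $t$ and $v$ tamely. Pull back the last identity and differentiate it to get
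$$\sum_jd\xi_j\wedge dy_j=dv\wedge d\iota+\sum_jd\xi_j\wedge d(y_j-\pi_j).$$
By (3.1), $\mathcal L$ is $\sigma$-isotropic.

The quantity $\Lambda_W(c_1,c_2)$ is a superposition, with total weight $\lambda^{O(1)}$, of integrals
$$\int e^{i\Psi}\,a\cdot(\chi_{m_1}\circ\pi_1)(\chi_{m_2}\circ\pi_2)\,dt,\qquad\Psi=\Psi_0+R\sum_j\xi_j\cdot\pi_j,$$
where $(\ell m_j,\xi_j)=z_j+O(\sigma)$. Let $Q$ be the product of a fixed cube containing $\operatorname{supp}a$ with cubes of side $O(\ell)$ containing $\operatorname{supp}\chi_{m_j}$.

Suppose that $\|d\Psi\|<\sigma R$ at a point of $\iota(\mathbb C^N)$ within $3\ell$ of $Q$. Then $R^{-1}d\Psi=v\cdot d\iota$ there with $|v|<\sigma$, and so $(z_1,z_2)\in\mathcal L$. If there is no such point, Lemma 5.2 applies with $K=\sigma R\ell=\sigma^{-1}$. ∎

### 5.3. The induction

**Proposition 5.4.** *There is $C_0$, depending only on $d_1,d_2$, such that for every frame at scale $R\in[\sigma^{-5},\lambda]$ and all $R$-arrays,*
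$$|\Lambda_W(c_1,c_2)|\lesssim\sigma^{-C_0}R^\epsilon\big(\mathcal K_k(T_\lambda)+\lambda^{-M}\big)\|c_1\|_{p_1}\|c_2\|_{p_2},$$
*with $k=O(1)$.*

*Proof.* Normalize $\|c_j\|_{p_j}=1$.

Suppose first that $R\le\sigma^{-6}$. The function $f_{c_j}$ is supported in the interior of a cube of side $O(1)$, and its $C^{d_j+1}$ norm is $O(\sigma^{-C_0/2})$. Expand it in a Fourier series on this cube. The map $W_j$ sends each term to a multiple of a chirp, and the estimate follows.

Now let $R>\sigma^{-6}$. Let $\mathcal E'$ be given by Lemma 3.4 for $\epsilon/4$, and put $r'=\min\mathcal E'$. Let $\mathcal E$ be given by Proposition 4.1 for $n=2d_1$ and $\epsilon'=\epsilon r'/12$.

We will deduce the estimate at scale $R$ from the estimates at scales $\tau R$, where $\sigma\le\tau\le\sigma^{r'\min\mathcal E}$. Since $\sigma=\lambda^{-\epsilon}$, the number of steps depends only on $\epsilon$ and the dimensions. All degrees, complexities and constants therefore stay bounded.

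*Step 1: partition.* Tile $V_1$ and $V_2$ by grid cubes of side $\sigma$. When restricting arrays, identify a set of centers with the union of its cubes. Let $Z$ be the set of centers of the cubes that meet the support of $c_1$. Take $\mathcal L$ from Lemma 5.3.

Let $\mathcal I$ consist of the bounded vertical fibers of $V_1$ and the images under $\mathcal L^{-1}$ of the bounded vertical fibers of $V_2$. These sets are $\sigma$-isotropic by Lemma 3.3. Proposition 4.1 provides a scale $\tau_0$ and sets $Y\subset Z$. Put
$$H=C\tau_0^{-\epsilon'},\qquad w_Y=(|Y|/|Z|)^{1/2},$$
and let $Y^*$ be the set of centers in $\mathcal L(Y)$. By Lemma 5.3,
$$\Lambda_W(c_1|_Y,c_2)=\Lambda_W(c_1|_Y,c_2|_{Y^*})+\text{negligible}.$$

We have $\sum w_Y^2\ge1/H$. Each of the families $\{Y\}$ and $\{Y^*\}$ has overlap at most $H$. In each family, the sum of $w_Y$ over the members lying above a given base point is at most $H$.

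For $1<p\le2$, Hölder's inequality at each fixed $m$ therefore gives
$$\sum_Yw_Y^{2-p}\|(c_1|_Y)_m\|_{p'}^p\le H^{2-p}\Big(\sum_Y\|(c_1|_Y)_m\|_{p'}^{p'}\Big)^{p-1}\le H\|(c_1)_m\|_{p'}^p .$$
For $p=1$ the resulting bound is immediate. The same argument applies to $c_2$. Summing in $m$, we obtain
$$\sum_Yw_Y^2\Big(\frac{\|c_1|_Y\|_{p_1}}{w_Y}\Big)^{p_1}\le H,\qquad\sum_Yw_Y^2\Big(\frac{\|c_2|_{Y^*}\|_{p_2}}{w_Y}\Big)^{p_2}\le H.\tag{5.1}$$

Call $Y$ *good* if both quotients in (5.1) are at most $4H^2$. By Markov's inequality, the good sets contain a proportion at least $1/(2H)$ of $Z$. Moreover,
$$\sum_{Y\text{ good}}\|c_1|_Y\|_{p_1}\|c_2|_{Y^*}\|_{p_2}\le16H^4 .$$

Remove the good sets from $Z$ and repeat until $Z$ is empty. Since $|Z|\lesssim\sigma^{-2d_1}$, each of the $O(1)$ possible values of $\tau_0$ occurs $O(H\log(1/\sigma))=O(H^2)$ times. Up to a negligible error, we have written $\Lambda_W(c_1,c_2)$ as a sum of terms $\Lambda_W(c_1|_Y,c_2|_{Y^*})$. Those with a given $\tau_0$ satisfy
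$$\sum_Y\|c_1|_Y\|_{p_1}\|c_2|_{Y^*}\|_{p_2}\lesssim H^6\lesssim\tau_0^{-\epsilon r'/2}.\tag{5.2}$$

*Step 2: rescaling.* By property 2 of Proposition 4.1 and Lemma 3.3, the cubes of $Y$ lie in a $\tau_0$-isotropic set, and so do those of $Y^*$. Lemma 3.4 splits each term into $O(1)$ groups. Each group has a scale $\tau\in[\tau_0,\tau_0^{r'}]$ and consists of $O(\tau^{-\epsilon/2})$ terms in which both arrays are supported in $\tau$-slabs.

Apply Lemma 5.1 to both arrays in such a term. Composing the resulting isometries with $W_1,W_2$ gives a frame at scale $\tau R$, and the errors contribute negligibly. The induction hypothesis bounds the group by a constant times
$$\tau^{-\epsilon/2}\,\sigma^{-C_0}(\tau R)^\epsilon\big(\mathcal K_k(T_\lambda)+\lambda^{-M}\big)\|c_1|_Y\|_{p_1}\|c_2|_{Y^*}\|_{p_2}.$$
The factor $\tau^{\epsilon/2}\le\tau_0^{\epsilon r'/2}$ cancels the loss in (5.2). ∎

### 5.4. Proof of Theorem 1.1

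Take $R=\lambda$ and the identity frame. Given $f_j$ with $\|f_j\|_{p_j}=1$, set
$$(c_j)_m=1_{|\xi|\le C\lambda}\,\widehat{\psi_mf_j}$$
for those $m$ for which $\operatorname{supp}\chi_m$ meets the corresponding projection of $\operatorname{supp}a$. The Hausdorff–Young inequality gives $\|c_j\|_{p_j}\lesssim1$.

For $|\xi|>C\lambda$, each integration by parts in $\int e^{i(\lambda\Phi+y\cdot\xi)}a\chi_m\,dy$ gains $\sigma^2\lambda/|\xi|$, and the same holds in $x$. Hence $\Lambda(f_1,f_2)-\Lambda(f_{c_1},f_{c_2})$ is negligible. Proposition 5.4 now yields
$$\|T_\lambda\|_{p\to q}\lesssim\lambda^{(C_0+1)\epsilon}\big(\mathcal K_k(T_\lambda)+\lambda^{-M}\big).$$
Since $\epsilon$ and $M$ are arbitrary, the theorem follows. ∎

## 6. Proofs of Corollaries 2.1 and 2.2

### 6.1. Proof of Corollary 2.1

Apply Theorem 1.1 with $p=2$, phase $x\cdot\gamma(y)$ and amplitude $a_0(x)b(y)$, where $a_0$ is a bump function. After rescaling, the hypothesis gives
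$$\|Ef\|_{L^q(B)}\lesssim_\epsilon R^\epsilon\|f\|_2\tag{6.1}$$
for all $f$ and all balls $B$ of radius $R\ge1$.

Let $\mathsf k$ be the convolution kernel of $EE^*$, and let $\mathsf k_R$ be its smooth dyadic piece at $|x|\sim R$. Localize to balls of radius $R$, and expand the dyadic cutoff by Fourier inversion. Then (6.1) and its dual give
$$\|\mathsf k_R*g\|_q\lesssim R^{2\epsilon}\|g\|_{q'} .$$
Finite type implies $\|\mathsf k_R\|_\infty\lesssim R^{-c}$ for some $c>0$ [St, Chapter VIII, Theorem 2]. Interpolation, with $\epsilon$ small, gives a summable $L^{\tilde q'}\to L^{\tilde q}$ bound. Thus $E$ maps $L^2$ to $L^{\tilde q}$. ∎

### 6.2. Proof of Corollary 2.2

Choose a Schwartz function $\varphi\ge1_{[-1,1]}$ with compactly supported Fourier transform. Fourier inversion of $\varphi(\lambda(\Phi-P_1-P_2))$ gives
$$\mathcal S_k(\lambda)\lesssim\lambda^{-1}\int_0^{C\lambda}\|T_\mu\|_{p\to q}\,d\mu .$$
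Since $\nu\le1$, this proves one implication.

For the converse we use the stationary set theorem [BGZZ]. It states that, for a bounded semialgebraic function $\Psi$ of complexity $O(1)$ on a cube $U$,
$$\Big|\int_Ue^{i\Psi}\Big|\lesssim\sup_c|\{t\in U:|\Psi(t)-c|\le1/2\}|.\tag{6.2}$$
The same bound holds for any tame set $U$: extend $\Psi$ to a cube by $Nt_1$ and let $N\to\infty$.

Consider the integral of the kernel against two normalized chirps. Split it over $O(\lambda^{(d_1+d_2)\epsilon})$ cubes of side $\lambda^{-\epsilon}$. On each cube, replace $\lambda\Phi$ by a Taylor polynomial and $a$ by the positive part $\tilde a$ of a Taylor polynomial, with errors $O(\lambda^{-2})$.

Apply (6.2) on the part of $B_1\times B_2$ in this cube where $\tilde a>s$. For $s\ge\lambda^{-1}$, the normalized integral over this set is $O(\mathcal S_k(\lambda)/s)$. Integrating in $s$, we obtain
$$\mathcal K_k(T_\lambda)\lesssim\lambda^{(d_1+d_2)\epsilon}\big(\mathcal S_{k^2}(\lambda)\log\lambda+\lambda^{-1}\big),$$
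where we have used that $\mathcal S_k$ increases with $k$. Theorem 1.1 completes the proof. ∎
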